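\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{propos}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\s}{\mathfrak s}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\f}{\mathfrak f}
\newcommand{\tl}{\mathfrak t}
\newcommand{\K}{\mathbb K}
\newcommand{\Z}{\mathbb Z}
\newcommand{\LL}{\mathcal L}
\DeclareMathOperator{\ad}{ad}

\title{Just infinite Lie algebras of finite width and Carnot algebras of slow growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

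\begin{abstract}
A positively graded Lie algebra has finite width if the dimensions of its homogeneous components are bounded. It is just infinite if it is infinite-dimensional and all its nonzero graded ideals have finite codimension.

We prove that a just infinite Lie algebra of finite width over an algebraically closed field of characteristic zero is solvable, or commensurable with the positive part of a loop algebra or of the Witt algebra. As an application, we show that there are exactly thirteen non-solvable naturally graded Lie algebras (Carnot algebras) of width two.
\end{abstract}

\maketitle

\section*{Introduction}

A Lie algebra $\g=\oplus_{i\ge1}\g_i$ is naturally graded, or a Carnot algebra, if $[\g_1,\g_i]=\g_{i+1}$ for all $i$. These are the graded algebras attached to lower central series, and the dimensions of their components measure growth. In characteristic zero the slowest infinite-dimensional one is Vergne's algebra $\m_0$ \cite{V}. Millionshchikov \cite{Mil} classified the real and complex Carnot algebras of ``width $\frac32$'', that is, those with
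\begin{equation}\label{3/2}
\dim\g_i+\dim\g_{i+1}\le3,\qquad i\ge1.
\end{equation}
Over $\mathbb C$ the infinite-dimensional ones are the central extensions of $\m_0$, the maximal nilpotent subalgebras $\n_1,\n_2$ of the affine algebras $A_1^{(1)},A_2^{(2)}$, and one central extension $\n_2^3$ of $\n_2$. His proof builds the algebras one component at a time, and he left width two open.

The general problem of describing graded Lie algebras of finite width was posed by Shalev and Zelmanov \cite{SZ1,SZ2}. Its basic case is that of just infinite algebras, which play the role of simple ones. The conjectured answer in characteristic zero is that such an algebra is solvable, or commensurable with the positive part of a loop algebra or of the Witt algebra. Simple $\Z$-graded algebras of finite growth are known by Mathieu's theorem \cite{Mat1}, but a positively graded algebra has no component of degree zero in which to look for a Cartan subalgebra.

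Apart from \cite{Mil}, classification results were known for algebras of width one with two generators (Fialowski \cite{Fial}), for algebras of finite coclass \cite{SZ1}, and for thin algebras \cite{CMNS}. For arbitrary finite width, Mart\'\i nez and Zelmanov \cite{MZ2} proved local nilpotency when all homogeneous elements are ad-nilpotent. The picture is different in positive characteristic \cite{CMN} and for superalgebras \cite{MP}. In this paper we prove the conjecture for every finite width, with no assumption on the degrees of the generators.

The paper is organized as follows. Section \ref{s1} contains the examples and the theorems that we quote. In Section \ref{s2} we study the ideals of a just infinite algebra and obtain a criterion for it to come from a loop algebra. The key step is Proposition \ref{key} in Section \ref{s3}: two commuting elements of different degrees that act non-nilpotently produce a non-graded subalgebra of finite codimension, to which Cartan's classification of primitive Lie algebras applies. Section \ref{s4} treats ad-nilpotent elements. The idea of passing to Jordan algebras there comes from \cite{MZ2}, and Lemma \ref{jordan} is close to results of \cite{MZ1}. Section \ref{s5} characterizes the Witt algebra. Sections \ref{s6} and \ref{s7} contain the main results, which hold over any algebraically closed field $\K$ of characteristic zero. The notation is explained in Section \ref{s1}.

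\medskip
\noindent{\bf Theorem \ref{main}.} {\it A just infinite Lie algebra of finite width has an abelian ideal of finite codimension, or it is a graded subalgebra of finite codimension in some $\LL(\s)\rtimes\K D_r$ or, after rescaling the degrees, in $W^+$.}

\medskip
\noindent{\bf Theorem \ref{growth}.} {\it An infinite-dimensional Carnot algebra of finite width and growth rate less than $\frac73$ either maps onto $\m_0$ or has a finite-dimensional ideal with quotient $\n_1$, $\n_2$ or $\p$. The constant $\frac73$ is sharp.}

\medskip
\noindent{\bf Theorem \ref{two}.} {\it There are exactly thirteen non-solvable Carnot algebras of width two.}

\medskip
The last theorem comes with an explicit list, and the infinite-dimensional complex classification of \cite{Mil} follows from it. We do not list the solvable algebras of width two; in particular, we do not extend the finite-dimensional tables of \cite{Mil}.

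\section{Infinite-dimensional $\mathbb N$-graded Lie algebras}\label{s1}

Throughout, $\g=\oplus_{i\ge1}\g_i$ is a graded Lie algebra over $\K$ with finite-dimensional components.

\begin{definition}
The \emph{width} of a graded space is the supremum of the dimensions of its components. The ideals $\g_{\ge k}=\oplus_{i\ge k}\g_i$ are the \emph{tails} of $\g$. The algebra $\g$ is \emph{just infinite} if $\dim\g=\infty$ and every nonzero graded ideal contains a tail. The \emph{growth rate} of a Carnot algebra is $\delta(\g)=\liminf F_\g(n)/n$, where $F_\g(n)=\sum_{i\le n}\dim\g_i$.
\end{definition}

The algebra $\g$ is finitely generated if and only if $[\g,\g]$ contains a tail. If $\g$ is generated in degrees $\le s$, then an ideal containing $s$ consecutive components contains all later ones. By Zorn's lemma, a finitely generated infinite-dimensional $\g$ therefore has a just infinite quotient.

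\begin{example}
The algebra $\m_0$ has a basis $x,y_0,y_1,\dots$ with $\deg x=1$, $\deg y_k=k+1$, $[x,y_k]=y_{k+1}$ and $[y_j,y_k]=0$. The positive part $W^+$ of the Witt algebra has a basis $e_1,e_2,\dots$ with $\deg e_i=i$ and $[e_i,e_j]=(j-i)e_{i+j}$.
\end{example}

\begin{example}
Let $\s=\oplus_{j\in\Z/m}\s_j$ be a finite-dimensional simple Lie algebra with a $\Z/m$-grading. The positive part of its loop algebra is
$$\LL(\s)=\oplus_{n\ge1}\s_n\otimes t^n .$$
For a positive multiple $r$ of $m$ it has the derivation $D_r=t^{r+1}d/dt$ of degree $r$. We say that $\g$ is \emph{of loop type} if some tail of $\g$ is isomorphic, as a graded algebra, to a tail of some $\LL(\s)$.
\end{example}

\begin{example}\label{three}
The following three algebras $\LL(\s)$ are Carnot algebras; see \cite[Ch.~8]{Kac}.
$$
\begin{array}{c|c|c|c|c}
&\s&\text{type and Kac coordinates}&\dim\s_1,\dots,\dim\s_m&\delta\\ \hline
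\n_1&\mathfrak{sl}_2&A_1^{(1)},\ (1,1)&2,1&3/2\\
\n_2&\mathfrak{sl}_3&A_2^{(2)},\ (1,1)&2,1,1,1,2,1&4/3\\
\p&\mathfrak{sl}_3&A_2^{(2)},\ (1,0)&2,1,2,3&2
\end{array}
$$
They are finitely presented \cite{GL}. The first two have generators $a,b$ of degree one and the defining relations
$$\n_1:\ (\ad a)^3b=(\ad b)^3a=0,\qquad \n_2:\ (\ad b)^2a=(\ad a)^5b=0 .$$
\end{example}

We shall use the following three theorems. An element $z$ is a \emph{sandwich} if $(\ad z)^2=0$.

\begin{theorem}[Fialowski \cite{Fial}; see also \cite{SZ1}]\label{fial}
If $\dim\g_i=1$ for all $i\ge1$ and $[\g_i,\g_j]\ne0$ for all $i\ne j$, then $\g\cong W^+$ as a graded algebra.
\end{theorem}

\begin{theorem}[Kostrikin and Zelmanov \cite{KZ}]\label{kz}
A Lie algebra generated by finitely many sandwiches is nilpotent.
\end{theorem}

\begin{theorem}[Cartan; see Guillemin \cite{Gu}]\label{cartan}
Let $\h$ be an infinite-dimensional Lie algebra with a maximal subalgebra of finite codimension that contains no nonzero ideal of $\h$. Then $\h$ embeds densely in one of the algebras $W_n,S_n,CS_n,H_n,CH_n,K_n$ of formal vector fields.
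\end{theorem}

This is the classification of primitive linearly compact Lie algebras, applied to the completion of $\h$. Each algebra in the list has a standard filtration by open subspaces. The positive part of the associated graded algebra is finitely generated, and the dimensions of its components tend to infinity, except for $W_1=\K[[z]]\,d/dz$.

\begin{lemma}\label{deriv}
Let $D$ be a derivation of degree $r>0$ of a tail of $\LL(\s)$ or of $W^+$. In the first case $D$ agrees on some tail with $\ad(z\otimes t^r)+\kappa D_r$, where $z\in\s_r$ and the second term is absent unless $m\mid r$. In the second case $D$ agrees on some tail with $\kappa\ad e_r$. Here $z$ and $\kappa\in\K$ are unique.
\end{lemma}

\begin{proof}
Uniqueness is clear. In the loop case let $\theta$ be multiplication by $t^m$. The operator $T=[D,\theta]$ satisfies $T[u,v]=[u,Tv]$, so it commutes with $\theta$ on commutators, hence on some tail $\tl$. It induces an endomorphism of the simple $\s$-module $\tl/(\theta-1)\tl\cong\s$, that is, a scalar. Thus $T$ is a multiple of $t^{r+m}$ on $\tl$, and is zero there unless $m\mid r$. After subtracting a multiple of $D_r$, the derivation $D$ commutes with $\theta$ on $\tl$. It then induces a derivation of $\s$ of degree $r$, which equals $\ad z$ for some $z\in\s_r$.

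In the Witt case write $De_u=f(u)e_{u+r}$. The Leibniz rule reads
\begin{equation}\label{der}
(v-u)f(u+v)=(v-u-r)f(u)+(v-u+r)f(v),
\end{equation}
and $f(u)=u-r$ is a solution. For large $v>r$ put $\kappa_v=f(v)/(v-r)$ and $g(u)=f(u)-\kappa_v(u-r)$. Then $g(v)=0$, so $g(u+v)=(1+\frac r{u-v})g(u)$ for $u>v$. Hence $g(u+jv)$ is $g(u)$ times a rational number of size $O(j^{r/v})=o(j)$. For every $\mathbb Q$-linear map $\ell\colon\K\to\mathbb Q$ it follows that $\ell(f(w))/w\to\ell(\kappa_v)$ as $w$ runs through a progression with difference $v$. A progression with difference $vv'$ shows that $\kappa_v=\kappa_{v'}$.
\end{proof}

\section{Just infinite Lie algebras and their tails}\label{s2}

\begin{lemma}\label{hered}
Let $\g$ have finite width, and let $\h$ be a non-solvable graded ideal. Suppose that every nonzero graded ideal of $\g$ contained in $\h$ has finite codimension in $\h$. Then all tails of $\h$ are finitely generated, and $\h$ is just infinite.
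\end{lemma}

\begin{proof}
If $\tl$ is a tail of $\h$, the terms $\tl^k$ of its lower central series are nonzero ideals of $\g$, so they contain tails of $\h$. In particular $\tl$ is finitely generated.

Suppose $\h$ is not just infinite, and let $I\ne0$ be a maximal graded ideal of $\h$ of infinite codimension. It is not an ideal of $\g$, so $YI\not\subset I$ for some $Y=\ad y$ with $y\in\g_a$. The space $I+YI$ is a larger graded ideal of $\h$, so it contains a tail $\tl$ of $\h$. Put
$$I_k=\{u\in\h:\ Y^ju\in I\text{ for }0\le j<k\}.$$
Then $Y^k$ embeds $I_k/I_{k+1}$ in $\h/I$. If $u_1,\dots,u_k\in I$, the commutator $[u_1,\dots,u_k]$ lies in $I_k$, and
$$Y^k[u_1,\dots,u_k]\equiv k!\,[Yu_1,\dots,Yu_k]\pmod I .$$
So the image of this embedding contains the image of $\tl^k$. For every $r$ and all large $n$ we obtain
$$\dim\h_n\ge\sum_{k=1}^r\dim(\h/I)_{n+ka}.$$
If $\h$ is generated in degrees $\le s$, then $\h/I$ has a nonzero component among any $s$ consecutive ones. Summing over $s$ consecutive values of $n$ shows that the width of $\h$ is at least $r/s$. This is impossible for large $r$.
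\end{proof}

\emph{From here to the end of Section \ref{s5}, $\g$ is a non-solvable just infinite Lie algebra of finite width $d$.}

\begin{lemma}\label{basic}
{\rm(a)} Every tail of $\g$ is finitely generated and just infinite, and has zero centralizer in $\g$.

{\rm(b)} If a subalgebra $\h\subset\g$ contains a tail, then every nonzero ideal of $\h$, graded or not, has finite codimension.

{\rm(c)} For every field $\K'\supset\K$ the algebra $\g\otimes\K'$ is just infinite.

{\rm(d)} $\g$ has no nonzero sandwiches.
\end{lemma}

\begin{proof}
(a) Apply Lemma \ref{hered}. The centralizer of a tail is a graded ideal. If it were nonzero, some tail would be abelian.

(b) Let $\tl\subset\h$ be a tail and $I\ne0$ an ideal of $\h$. By (a), $I\cap\tl\supset[I,\tl]\ne0$. The highest components of the elements of $I\cap\tl$ span a nonzero graded ideal of $\tl$. This ideal has finite codimension, and hence so does $I$.

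(c) Let $U_k$ be the set of $u\in\g_n$ that generate an ideal containing $\g_{\ge k}$. Only finitely many components need to be tested, so $U_k$ is Zariski open, being defined by rank conditions. These sets increase and cover $\g_n\setminus0$, so one of them equals $\g_n\setminus 0$. By the Nullstellensatz the same rank conditions hold for every nonzero $u\in\g_n\otimes\K'$.

(d) This argument goes back to Grishkov \cite{Gr}. The highest component of a sandwich is a sandwich, so suppose $z\ne0$ is a homogeneous one. The ideal generated by $z$ contains a tail $\tl$. Choose homogeneous generators $g_1,\dots,g_r$ of $\tl$, of degrees less than $k$. The span of the sandwiches of the completion $\prod\g_i$ is invariant under all automorphisms $\exp(\tau\ad y)$, so its image in $\g/\g_{\ge k}$ is an ideal. Hence there are finitely many sandwiches of the completion whose span contains elements $g_j+(\text{terms of degree}\ge k)$, $j=1,\dots,r$. By Theorem \ref{kz} these elements generate a nilpotent algebra. Taking lowest terms shows that $\tl$ is nilpotent, a contradiction.
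\end{proof}

We record a simple fact for later use. Let $X$ be an operator of degree $p>0$ on a $\Z$-graded space $V$ of finite width, and let $\mu\ne0$. Then
\begin{equation}\label{coker}
\dim V/(X-\mu)V<\infty .
\end{equation}
Indeed, modulo $(X-\mu)V$, any finite set of homogeneous elements can be moved into $p$ consecutive components by powers of $X/\mu$.

Finite-dimensional quotients of tails are also used in \cite{PY}, and central polynomials serve a purpose similar to ours in \cite{Mat2}.

\begin{propos}\label{loop}
If some tail of $\g$ has an ideal of finite codimension that contains no tail, then $\g$ is of loop type.
\end{propos}

\begin{proof}
The images of the tails in the finite-dimensional quotient stabilize at a nonzero algebra. It is perfect, because the derived algebra of a tail contains a tail. Passing to a simple quotient $\s$, we get a tail $\tl$ and a homomorphism $\rho\colon\tl\to\s$ that is surjective on every smaller tail. The graded homomorphism
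$$\hat\rho\colon\tl\to\s\otimes\K[t],\qquad\hat\rho(u)=\rho(u)\otimes t^n\quad(u\in\g_n),$$
is injective by Lemma \ref{basic}(a). Let $\rho_\tau$ be its value at $t=\tau\in\K^\times$.

The group $G=\{\tau:\ker\rho_\tau=\ker\rho\}$ is finite, since otherwise $\ker\rho$ would be graded and would contain a tail. So $G$ is the group of $m$-th roots of unity for some $m$. For $\tau\in G$ we have $\rho_\tau=\sigma_\tau\rho$ with $\sigma_\tau\in\operatorname{Aut}\s$. This action of $G$ defines a $\Z/m$-grading of $\s$ with $\rho(\g_n)\subset\s_n$.

By Burnside's theorem, the products of the operators $\ad\rho(u)$, with $u\in\tl$ homogeneous, span $\operatorname{End}\s$. Evaluate a multilinear central polynomial of $\operatorname{End}\s$ \cite{Raz} on such products. This expresses the identity operator as a linear combination of products that all have the same total degree $k>0$. Hence $\rho(\g_n)\subset\rho(\g_{n+k})$, and the sequence $\rho(\g_n)$ is eventually periodic with period $k$. We may replace $k$ by a multiple and assume $m\mid k$.

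Let $\tau_1,\dots,\tau_{k/m}$ represent the $k$-th roots of unity modulo $G$. The maps $\rho_{\tau_i}$ have distinct kernels, so together they map $\tl$ onto $\s^{k/m}$. The image of any smaller tail is an ideal projecting onto each factor, so it is also $\s^{k/m}$. For large $n$ the image of $\g_n$ depends only on $n\bmod k$. Summing over one period gives
$$\sum\dim\rho(\g_n)\ge\frac km\dim\s=\sum\dim\s_n .$$
Thus $\rho(\g_n)=\s_n$ for all large $n$.
\end{proof}

\begin{corollary}\label{descent}
If $\g\otimes\K'$ is of loop type for an algebraically closed field $\K'\supset\K$, then so is $\g$.
\end{corollary}

\begin{proof}
For some tail $\tl$, multiplication by $t^m$ acts on $\tl\otimes\K'$. Applying a suitable $\K$-linear map $\K'\to\K$, we obtain a nonzero operator $T$ of degree $m$ on $\tl$ with $T[u,v]=[u,Tv]$. Its kernel and image are graded ideals of the just infinite algebra $\tl$, so $T$ is injective. The ideal $(T-1)\tl$ therefore contains no nonzero homogeneous element. It has finite codimension by \eqref{coker}, and Proposition \ref{loop} applies.
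\end{proof}

\section{Commuting elements and subalgebras of finite codimension}\label{s3}

Fix positive integers $p\ne q$. By a \emph{module} we mean a $\Z$-graded space of finite width with two operators $X,C$ of degrees $p,q$. We call it \emph{triangular} if it has a finite chain of graded submodules on whose factors $X$ and $C$ commute.

\begin{lemma}\label{pairing}
Let $V,V'$ be triangular modules, and let $\lambda,\gamma\in\K^\times$. Every bilinear form $B$ on $V\times V'$ satisfying
\begin{equation}\label{equiv}
\begin{split}
B(Xu,v)+B(u,Xv)&=\lambda B(u,v),\\ B(Cu,v)+B(u,Cv)&=\gamma B(u,v)
\end{split}
\end{equation}
has finite rank.
\end{lemma}

\begin{proof}
We prove this more generally for forms on $V_0\times V_0'$, where $V_0\subset V$ and $V_0'\subset V'$ are submodules of finite codimension, not necessarily graded.

\emph{Step 1: reduction to commuting operators.} Suppose the assertion holds for $(U,V')$ and for $(V/U,V')$, where $U$ is a graded submodule. Then the annihilator $V_1'\subset V_0'$ of $V_0\cap U$ is a submodule of finite codimension. The form induced on $V_0/(V_0\cap U)\times V_1'$ has finite rank, and hence so does $B$. The same argument applies in the second variable.

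We may therefore assume that $V,V'$ are modules over $S=\K[X,C]$, of width at most $d'$, say. Applying the same reduction to the $X$-torsion submodules, we may also assume that on each of $V,V'$ the operator $X$ is either injective or locally nilpotent.

\emph{Step 2: annihilators.} Give $X,C$ the weights $p,q$. There are $d'+1$ monomials $X^{qi}C^{p(d'-i)}$ of weight $pqd'$. So every homogeneous element of $V$ or $V'$ is killed by a nonzero weighted homogeneous polynomial of weight $pqd'$. If $X$ is injective on $V$, then a single nonzero weighted homogeneous polynomial kills $V$, because $V[X^{-1}]$ is finitely generated over $\K[X^{\pm1}]$. The same holds for $V'$.

For $f\in S$ put $f^\dagger=f(\lambda-X,\gamma-C)$, so that $B(u,fv)=B(f^\dagger u,v)$. We claim that if $f_1,f_2\neq0$ are weighted homogeneous, then $f_1$ and $f_2^\dagger$ are coprime. A common irreducible factor $h$ would be an eigenvector of both Euler operators
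$$pX\partial_X+qC\partial_C,\qquad p(X-\lambda)\partial_X+q(C-\gamma)\partial_C .$$
Their difference $p\lambda\partial_X+q\gamma\partial_C$ lowers degree, so it would kill $h$. Then $h$ would be a polynomial in $q\gamma X-p\lambda C$, and linear by irreducibility. Such a polynomial is not weighted homogeneous, since $p\ne q$ and $\lambda\gamma\ne0$. This proves the claim. By B\'ezout's theorem, the ideal $(f_1,f_2^\dagger)$ contains a nonzero polynomial in $X$ of degree at most $\deg f_1\deg f_2$.

\emph{Step 3: there is a polynomial $g\ne0$ with $B(g(X)u,v)=0$ for all $u,v$.} Choose nonzero polynomials $h,h'$ with $h(X)V\subset V_0$ and $h'(X)V'\subset V_0'$. The form $B(h(X)u,h'(X)v)$ on $V\times V'$ satisfies \eqref{equiv}. If $g$ works for it, then $g\,h\,h'^\dagger$ works for $B$. So we may assume $V_0=V$ and $V_0'=V'$.

If $X$ is locally nilpotent on both modules, then $B=0$, because $\lambda\ne0$. Otherwise we may assume by symmetry that $X$ is injective on $V'$. Then $V'$ is killed by a weighted homogeneous $f_2\neq0$. Let $u\in V$ be homogeneous and killed by a weighted homogeneous $f_1\ne0$. The ideal $(f_1,f_2^\dagger)$ sends $u$ into the left kernel of $B$. If $X$ is injective on $V$, we can take $f_1$ independent of $u$, and Step 2 gives $g$. If $X$ is locally nilpotent on $V$, take $f_1$ of weight $pqd'$. Modulo the left kernel, $u$ is then killed by a power of $X$ and by a nonzero polynomial in $X$ of degree at most $b=pqd'\deg f_2$. So $g=X^b$ works.

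\emph{Step 4.} Let $Q,Q'$ be the quotients of $V_0,V_0'$ by the kernels of $B$. By Step 3 they are killed by nonzero polynomials in $X$. So they are finite sums of generalized eigenspaces $Q_\mu,Q'_\mu$ of $X$, and $B$ pairs $Q_\mu$ nondegenerately with $Q'_{\lambda-\mu}$. For $\mu\ne0$, the spaces $(X-\mu)^kV_0$ and $(X-\mu)^kV_0'$ have finite codimension by \eqref{coker}, so $Q_\mu$ and $Q_\mu'$ are finite-dimensional. Finally $Q_0$ is paired with $Q'_\lambda$, so it is finite-dimensional too.
\end{proof}

\begin{propos}\label{key}
Let $x\in\g_p$ and $c\in\g_q$ with $p\ne q$, and put $X=\ad x$, $C=\ad c$. Suppose there are graded subspaces $\g=E^0\supset E^1\supset\dots\supset E^r=0$, invariant under $X$ and $C$, such that $[X,C]E^i\subset E^{i+1}$ and $XC$ is not nilpotent on $\g/E^1$. Then $\g$ is of loop type.
\end{propos}

\begin{proof}
\emph{Step 1: a functional.} For each $i$ choose a homogeneous $u_i$ of degree $n_i\ge i$ with $(XC)^iu_i\notin E^1$. Fix a nonprincipal ultrafilter on $\mathbb N$. Let $\K'$ be the ultrapower of $\K$, an algebraically closed field, and let $M_k$ be the ultraproduct of the spaces $\g_{n_i+k}$, for $k\in\Z$. Then $M=\oplus_kM_k$ is a graded module over $\g'=\g\otimes\K'$ of width at most $d$. It is triangular, with the chain $E^jM$ obtained in the same way from the $E^j$.

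If $g_1,\dots,g_s$ are homogeneous generators of a tail, then $\g_n=\sum_j[g_j,\g_{n-\deg g_j}]$ for large $n$. Hence
\begin{equation}\label{tM}
\tl M=M\quad\text{for every tail }\tl\text{ of }\g'.
\end{equation}

The class of $(u_i)$ in $M/E^1M$ is not killed by any power of $XC$. So the localization of $M/E^1M$ at $XC$ is nonzero. It has finite width, hence is finitely generated over $\K'[X^{\pm1},C^{\pm1}]$, and has a one-dimensional quotient. This gives a nonzero functional $\varphi\colon M\to\K'$ with $\varphi\circ x=\lambda\varphi$ and $\varphi\circ c=\gamma\varphi$, where $\lambda\gamma\ne0$.

\emph{Step 2: a subalgebra.} The form $B(y,v)=\varphi(yv)$ on $\g'\times M$ satisfies \eqref{equiv}, so it has finite rank by Lemma \ref{pairing}. Thus the subalgebra
$$P=\{y\in\g':\varphi\circ y\in\K'\varphi\}$$
has finite codimension. It contains $x$ and $c$. It contains no tail: otherwise $[P,P]$, which kills $\varphi$, would contain a tail, contrary to \eqref{tM}.

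By Lemma \ref{basic}(c) and Corollary \ref{descent} we may now assume $\K'=\K$. Enlarge $P$ to a subalgebra that is maximal among those containing no tail. Let $\h$ be a minimal subalgebra strictly containing $P$. Then $\h$ contains a tail, and $P$ is a maximal subalgebra of $\h$. If $P$ contains a nonzero ideal of $\h$, this ideal has finite codimension by Lemma \ref{basic}(b), and Proposition \ref{loop} finishes the proof.

\emph{Step 3: the primitive case does not occur.} Suppose $P$ contains no nonzero ideal of $\h$. Then $\h$ is dense in an algebra $\hat\h$ from Theorem \ref{cartan}, so $\operatorname{gr}\h=\operatorname{gr}\hat\h$ for the standard filtration. Lift finitely many homogeneous generators of the positive part of $\operatorname{gr}\hat\h$ to $\h$. The lifts lie in $\g_1\oplus\dots\oplus\g_s$ for some $s$. Their commutators of length at most $n$ span a space of dimension at most $dsn$, so
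$$\sum_{j=1}^n\dim\operatorname{gr}_j\hat\h\le dsn\quad\text{for all }n.$$
Hence $\hat\h=W_1$. The operator $\ad[x,c]$ is nilpotent on $\h$, and therefore on $W_1$. A nonzero element of $W_1$ is not ad-nilpotent, as one sees by applying it repeatedly to $z^Nd/dz$ with $N$ large. So $[x,c]=0$. But commuting elements of $W_1$ are proportional, while $x$ and $c$ are nonzero and have different degrees.
\end{proof}

\begin{corollary}\label{comm}
If $\g$ contains two commuting homogeneous elements $x,c$ of different degrees, neither of which is ad-nilpotent, then $\g$ is of loop type.
\end{corollary}

\begin{proof}
By Proposition \ref{key} with $E^1=0$, it suffices to show that $XC$ is not nilpotent. Suppose $(XC)^n=0$. On a tensor product write $X_1,C_1$ and $X_2,C_2$ for the actions on the two factors. The bracket intertwines $X_1+X_2$ with $X$, and $C_1+C_2$ with $C$.

On $X^n\g\otimes C^n\g$ we have $C_1^n=X_2^n=0$. Hence $X_1^{2n}C_2^{2n}$ acts there as a multiple of $(X_1+X_2)^n(C_1+C_2)^n$, and
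$$[X^{3n}\g,C^{3n}\g]=0 .$$
Next, $X_2^{3k}$ belongs to the ideal generated by $(X_1+X_2)^k$ and $X_1^kX_2^k$. Therefore
$$[\g,X^{3k}\g]\subset X^k\g+[X^k\g,X^k\g].$$
Let $Z_k$ be the centralizer of $X^k\g$. These graded subalgebras increase with $k$, and the last inclusion gives $[\g,Z_k]\subset Z_{3k}$. Their union is thus a graded ideal. It contains $C^{3n}\g\ne0$, so it contains a tail. This tail is finitely generated, so it lies in some $Z_k$. By Lemma \ref{basic}(a), $X^k\g=0$, a contradiction.
\end{proof}

\section{Ad-nilpotent elements and Jordan algebras}\label{s4}

For a Jordan algebra $J$ we use the notation
$$R_pq=pq,\quad\{p,q,r\}=(pq)r+(rq)p-(pr)q,\quad V_{p,q}r=\{p,q,r\},\quad U_pq=\{p,q,p\}.$$
The algebra is \emph{nondegenerate} if $U_p\ne0$ for all $p\ne0$. We recall some standard facts \cite{McC,Loos}. If $p$ is nilpotent, then so is $R_p$. We have $2R_{pq}=V_{p,q}+V_{q,p}$ and $U_y^2=U_{y^2}$, and
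\begin{gather}
\{U_yq,p,U_yr\}=U_y\{q,U_yp,r\},\qquad\{y,z,U_yw\}=U_y\{z,y,w\},\label{J1}\\
V_{U_yq,z}+V_{U_yz,q}=2V_{y,\{q,y,z\}}.\label{J2}
\end{gather}
The \emph{local algebra} $J_y$ is the space $J/\ker U_y$ with the product $\{p,y,q\}$. It is a Jordan algebra with triple product $\{p,U_yq,r\}$. If $J$ is nondegenerate, then so is $J_y$, by \eqref{J1}. If $J$ is graded and $y$ is homogeneous, we grade $J_y$ by adding $\deg y$ to all degrees.

Let $S(J)$ be the span of the operators $V_{p,q}$, and let $s(J)$ be its width.

\begin{lemma}\label{jordan}
A nonzero nondegenerate graded Jordan algebra with $s(J)<\infty$ has a homogeneous element that is not nilpotent.
\end{lemma}

\begin{proof}
Take a counterexample with $s(J)$ minimal. Nondegeneracy gives $s(J)\ge1$. There is a homogeneous $y\ne0$ with $y^2=0$. Since $\{q,y,y\}=y^2q=0$, identity \eqref{J2} with $z=y$ gives $V_{U_yq,y}=0$. Then \eqref{J2} with $z=U_yr$ gives $V_{U_yq,U_yr}=0$. Thus, for all $p,q$,
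\begin{equation}\label{kill}
V_{p,y}\,U_y=0,\qquad V_{p,U_yq}\,U_y=0 .
\end{equation}

By \eqref{J1} and \eqref{kill}, $2R_{yz}U_yw=U_y\{z,y,w\}$. If $z$ is homogeneous, then $R_{yz}$ is nilpotent, so $z$ is nilpotent in $J_y$. Hence $J_y$ is a nonzero nondegenerate algebra whose homogeneous elements are nilpotent.

Let $P\subset S(J)$ be spanned by the $V_{p,U_yq}$, and $P'\subset S(J)$ by the $V_{U_yq,p}$. The operators of $P$ induce all of $S(J_y)$ on $J/\ker U_y$, and they kill $U_yJ$ by \eqref{kill}. By \eqref{J1}, the operators of $P'$ preserve $U_yJ\cong J_y$ and induce all of $S(J_y)$ on it. Both correspondences preserve degrees. So in every degree $n$
$$\dim(P+P')_n\ge\dim P_n+\dim\big(P'|_{U_yJ}\big)_n\ge2\dim S(J_y)_n .$$
Thus $s(J_y)\le s(J)/2$, contradicting minimality.
\end{proof}

\begin{propos}\label{nil}
If $\g$ contains a nonzero homogeneous ad-nilpotent element, then $\g$ is of loop type.
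\end{propos}

\begin{proof}
Let $a\ne0$ be such an element and $A=\ad a$, with $A^k\ne0=A^{k+1}$. Then $k\ge2$ by Lemma \ref{basic}(d). Choose a homogeneous Jordan basis for $A$, and give the vectors $u,Au,\dots,A^ju$ of a block the weights $-j,-j+2,\dots,j$. Let $F_i$ be the span of the basis vectors of weight at least $i$. This is the weight filtration of $A$. It is functorial and compatible with tensor products \cite[\S1.6]{Del}, so $[F_i,F_j]\subset F_{i+j}$. As $F_{-k}=\g$ and $F_{k+1}=0$, every $a'\in F_k=A^k\g$ satisfies $(\ad a')^3=0$. Replacing $a$ by a nonzero homogeneous $a'\in F_k$, we may assume $k=2$. Then
$$F_{-2}=\g,\qquad F_{-1}=\ker A^2,\qquad F_0\supset A\g,\qquad F_2=A^2\g .$$

By \cite{FGG}, the product $[[u,a],v]$ makes $J=\g/\ker A^2$ a Jordan algebra, and $J$ is nondegenerate because $\g$ has no nonzero sandwiches. Grade $J$ by adding $\deg a$ to all degrees. Each homogeneous $R_p$ is induced by an inner derivation of $\g$ of the same degree. So is each homogeneous $V_{p,q}=R_{pq}+[R_p,R_q]$, and hence $s(J)\le d$. By Lemma \ref{jordan} there is a homogeneous $b\in\g$ whose image in $J$ is not nilpotent. Put
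$$x=[a,b],\qquad b'=[x,b],\qquad c=[a,b'],\qquad a_1=A^2b .$$
Then $x,c\in F_0$ and $\deg c=2\deg x$. On $J=\g/F_{-1}$ the elements $x$ and $c$ act as $-R_b$ and $R_{b^2}$, so the product of these operators is not nilpotent.

We have $c=[a_1,b]$ and $A^2b'=Ac=[a_1,x]$. Therefore
$$[x,c]=[a_1,b']+[b,[a_1,x]],\qquad A^2[b,b']=[a_1,b']+2[x,c]+[b,[a_1,x]]=3[x,c].$$
So $[x,c]\in F_2$, and Proposition \ref{key} applies to the chain $E^i=F_{i-2}$.
\end{proof}

\section{A characterization of the Witt algebra}\label{s5}

\begin{propos}\label{witt}
Suppose that $[u,v]\ne0$ for all nonzero homogeneous $u,v\in\g$ of different degrees. Divide all degrees by their greatest common divisor. Then some tail of $\g$ is isomorphic to a tail of $W^+$.
\end{propos}

\begin{proof}
Let $i\ne j$ and $\g_i,\g_j\ne0$. The kernel of $\g_i\otimes\g_j\to\g_{i+j}$ misses the Segre variety, so $\dim\g_{i+j}\ge\dim\g_i+\dim\g_j-1$. If $\dim\g_i\ge2$, the dimensions of the components $\g_{j+ki}$, for $j>i$, would be unbounded. So the width is one. The set of degrees is closed under sums of distinct elements, so there is an $n_0$ with $\dim\g_n=1$ for all $n\ge n_0$.

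\emph{Step 1: choice of a basis.} For $n\ge n_0$ the subalgebra $\oplus_k\g_{kn}$ is isomorphic to $W^+$ by Theorem \ref{fial}. The only graded automorphisms of $W^+$ are $e_k\mapsto\tau^ke_k$. So each nonzero $u\in\g_n$ determines unique elements $\pi_k(u)\in\g_{kn}$ with
$$\pi_1(u)=u,\qquad[\pi_i(u),\pi_j(u)]=(j-i)\,n\,\pi_{i+j}(u).$$
Uniqueness gives $\pi_k(\tau u)=\tau^k\pi_k(u)$ and $\pi_k\pi_l=\pi_{kl}$.

Fix coprime $p,q\ge n_0$ and nonzero $e_p\in\g_p$, $e_q\in\g_q$ with $\pi_q(e_p)=\pi_p(e_q)$. For $n\ge n_0$ and $0\ne u\in\g_n$ write $\pi_n(e_p)=\alpha\pi_p(u)$ and $\pi_n(e_q)=\beta\pi_q(u)$. Applying $\pi_q$ and $\pi_p$ gives $\alpha^q=\beta^p$, so there is a unique $\tau$ with $\tau^p=\alpha$ and $\tau^q=\beta$. Thus there is a unique $e_n\in\g_n$ with
$$\pi_p(e_n)=\pi_n(e_p),\qquad\pi_q(e_n)=\pi_n(e_q).$$
By uniqueness, $\pi_k(e_n)=e_{kn}$.

Write $[e_u,e_v]=c(u,v)e_{u+v}$, and call the pair $(u,v)$ \emph{regular} if $c(u,v)=v-u$. We have shown that $(u,v)$ is regular whenever $\gcd(u,v)\ge n_0$. It remains to show that all pairs are regular.

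Fix $r\ge n_0$ and put $f(u)=c(r,u)-(u-r)$. The Jacobi identity for $e_r,e_u,e_v$ shows that \eqref{der} holds whenever $(u,v)$, $(u+r,v)$ and $(u,v+r)$ are regular. If in addition $r\mid v$ and $v>u$, we say that $v$ is \emph{admissible} for $u$. In that case $f(v)=0$, and
\begin{equation}\label{adm}
f(u+v)=\Big(1-\frac r{v-u}\Big)f(u).
\end{equation}

\emph{Step 2: $(r,u)$ is regular if $u$ has two distinct prime divisors $p_1,p_2\ge n_0$ that do not divide $r$.} Put $N=rp_1(u+r)$, which is prime to $p_2$. Choose a prime $p_3\ge n_0$ not dividing $Np_2$. By the Chinese remainder theorem there are $v>u$ and infinitely many $w>u+v$ with
$$N\mid v,\quad p_2\mid v+r,\quad p_3\mid u+v,\qquad Np_2\mid w,\quad p_3\mid w+r .$$
Then $v$ and $v+w$ are admissible for $u$: the three relevant pairs have the common divisors $p_1$, $u+r$, $p_2$. Also $w$ is admissible for $u+v$, the common divisors being $p_1$, $u+r$, $p_3$. Computing $f(u+v+w)$ in two ways by \eqref{adm}, we get
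$$\Big(1-\frac r{v+w-u}\Big)f(u)=\Big(1-\frac r{w-u-v}\Big)\Big(1-\frac r{v-u}\Big)f(u).$$
The rational coefficients on the two sides have different limits as $w\to\infty$. Hence $f(u)=0$.

\emph{Step 3.} Let $r,u\ge n_0$ be arbitrary. Choose $v>u+r$ such that each of $v$, $v+r$, $v+u$ has two distinct prime divisors $\ge n_0$ not dividing $ru(r+u)$. By Step 2, the pairs $(u,v)$, $(u+r,v)$, $(u,v+r)$, $(r,v)$ and $(r,u+v)$ are regular. Now \eqref{der} reads $(v-u-r)f(u)=0$, so $(r,u)$ is regular.
\end{proof}

\section{The main theorem}\label{s6}

\begin{theorem}\label{main}
Let $\g=\oplus_{i\ge1}\g_i$ be a just infinite Lie algebra of finite width over an algebraically closed field of characteristic zero. Then exactly one of the following holds.

{\rm A.} $\g$ has an abelian ideal of finite codimension.

{\rm B.} $\g$ is isomorphic to a graded subalgebra of finite codimension in $\LL(\s)\rtimes\K D_r$. Here $\s$ is a finite-dimensional simple Lie algebra with a $\Z/m$-grading, and $r$ is a positive multiple of $m$.

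{\rm C.} After dividing all degrees by a common factor, $\g$ is isomorphic to a graded subalgebra of finite codimension in $W^+$.
\end{theorem}

\begin{proof}
If $\g$ is solvable, the last nonzero term of its derived series gives A. Assume that $\g$ is not solvable.

Suppose $\g$ is of loop type. By Lemma \ref{deriv}, its action on the tails defines a graded homomorphism $\g\to\LL(\s)\rtimes\langle D_m,D_{2m},\dots\rangle$. This map is injective by Lemma \ref{basic}(a), and it sends a tail of $\g$ onto a tail of $\LL(\s)$. So the projection of $\g$ to $\langle D_m,D_{2m},\dots\rangle\cong W^+$ is a finite-dimensional graded subalgebra. Such a subalgebra has dimension at most one, which gives B.

Suppose $\g$ is not of loop type. By Proposition \ref{nil}, no nonzero homogeneous element is ad-nilpotent. By Corollary \ref{comm}, no two nonzero homogeneous elements of different degrees commute. Proposition \ref{witt} identifies a tail of $\g$ with a tail of $W^+$. Lemmas \ref{deriv} and \ref{basic}(a) then embed $\g$ in $W^+$, which gives C.

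The cases exclude one another. The algebras in B and C are not solvable. Those in B contain linearly independent commuting elements, and those in C do not.
\end{proof}

\begin{corollary}\label{carnot}
A just infinite Carnot algebra of finite width is isomorphic to $\m_0$, or to a graded subalgebra of finite codimension in $\LL(\s)$ with $m>1$, or to one in $\LL(\s)\rtimes\K D_1$ with $m=1$.
\end{corollary}

\begin{proof}
Case C is impossible because $\dim\g_1\ge2$. In case B with $r>1$, the generators lie in $\LL(\s)$, and hence so does $\g$.

In case A let $I$ be an abelian tail, $Z$ its centralizer, and $\q=\g/Z$. The finite-dimensional nilpotent algebra $\q$ acts faithfully on $I$. It is nonzero, since $\g$ has no nonzero finite-dimensional graded ideals. Let $z\ne0$ be a homogeneous central element of $\q$. Its kernel and image on $I$ are graded ideals of $\g$, so $z$ is injective. By \eqref{coker}, $I/(z-1)I$ is a nonzero finite-dimensional $\q$-module, and $z$ has nonzero trace on it. So $z\notin[\q,\q]$. It follows that $\q$ is abelian and $\q=\q_1$.

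The dimensions of the $I_n$ are thus eventually constant, and every nonzero element of $\q$ maps $I_n$ bijectively onto $I_{n+1}$ for large $n$. Since $\K$ is algebraically closed, $\dim\q=1$.

The center of $Z$ has finite codimension in $Z$, so the ideal $[Z,Z]$ is finite-dimensional and therefore zero. Thus $\g=\K x\ltimes Z$ with $\deg x=1$. The graded $\K[x]$-module $Z$ is generated by $Z_1$, and its nonzero graded submodules have finite codimension. So it is free of rank one, and $\g\cong\m_0$.
\end{proof}

\section{Carnot algebras of slow growth}\label{s7}

\begin{theorem}\label{growth}
Let $\g$ be an infinite-dimensional Carnot algebra of finite width with $\delta(\g)<\frac73$. Then either $\g$ maps onto $\m_0$, or $\g$ has a finite-dimensional graded ideal with quotient $\n_1$, $\n_2$ or $\p$.
\end{theorem}

\begin{proof}
Let $\q=\g/I$ be a just infinite quotient, and suppose $\q\not\cong\m_0$. By Corollary \ref{carnot}, $\q$ is of loop type and $\dim\s/m=\delta(\q)<\frac73$. So $m>1$ and $\q\subset\LL(\s)$. As $\s_1\ne0$, the grading of $\s$ comes from an automorphism of order exactly $m$.

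By \cite[Ch.~8]{Kac}, such a grading is described by an affine diagram $X_N^{(k)}$ with labels $a_0,\dots,a_l$, together with integers $s_0,\dots,s_l\ge0$. The $s_i$ are the degrees of the Chevalley generators, and $m=k\sum a_is_i$. If some $s_i\ge2$, then no root of degree one involves the $i$-th simple root, and $\q$ would be finite-dimensional. So $m\le kh$, where $h=\sum a_i$. The tables of affine diagrams give $\dim\s=lkh+N$, and hence
$$\delta(\q)\ge l+\frac N{kh}.$$
This excludes $l\ge3$. For $l=2$ the diagrams are $A_2^{(1)}$, $C_2^{(1)}$, $G_2^{(1)}$, $A_4^{(2)}$, $D_3^{(2)}$, $D_4^{(3)}$. The right side equals $\frac83,\frac52,\frac73,\frac{12}5,\frac52,\frac73$ respectively, so $l=2$ is excluded too.

For $A_1^{(1)}$ we have $m=2$. For $A_2^{(2)}$ we have $m\in\{2,4,6\}$, and $m=2$ gives $\delta(\q)=4$. The remaining gradings are those of Example \ref{three}. In each of them $\dim\s_1=2$, so $\q_1=\s_1\otimes t$ and $\q=\LL(\s)$.

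Since $\q$ is finitely presented, $I$ is finitely generated as an ideal, and $I_{n+1}=[\g_1,I_n]$ for large $n$. If $I$ were infinite-dimensional, then $I_n\ne0$ for all large $n$, and $\delta(\g)\ge\delta(\q)+1\ge\frac73$.
\end{proof}

The maximal nilpotent subalgebra of $G_2^{(1)}$ is a just infinite Carnot algebra with $\delta=\frac73$, so the bound is sharp. We now turn to width two.

\begin{propos}\label{solv}
A Carnot algebra of width two that maps onto $\m_0$ is solvable.
\end{propos}

\begin{proof}
Let $x,y\in\g_1$ map to $x,y_0\in\m_0$. Put $y_k=(\ad x)^ky$ and $w_k=[y,y_k]$. The kernel $I$ is the derived algebra of the subalgebra generated by the $y_k$, and $\dim I_n\le1$. Split $I$ into maximal nonzero \emph{segments} $\Sigma=I_a\oplus\dots\oplus I_b$, $b\le\infty$, such that $[\g_1,I_n]=I_{n+1}\neq0$ for $a\le n<b$. The segments are ideals of $\g$, so distinct segments commute. It suffices to show that an infinite segment is solvable, and that a finite segment with $a>5$ is nilpotent of class at most three.

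Let $\Sigma$ be infinite and not solvable. By Lemma \ref{hered} it is just infinite. By Theorem \ref{main} it has a tail in common with $W^+$, or with an algebra $\LL(\s)$ in which all $\s_j$ are one-dimensional, so that $m>1$. By Lemma \ref{deriv}, $\g_1$ acts on some tail of $\Sigma$ through a one-dimensional space. Then $[\g,\g]\supset\Sigma$ centralizes this tail, a contradiction.

Now let $\Sigma$ be finite with $a>5$, and regard elements of $\g$ as operators on $\Sigma$. Replacing $x$ by a suitable $x+\tau y$, choose a basis with
$$xv_n=v_{n+1},\qquad yv_n=\beta_nv_{n+1},\qquad a\le n<b .$$
Call $n$ \emph{marked} if $\beta_n\ne0$. The elements $w_1\in I_3$ and $w_3\in I_5$ act as zero. The relation $w_1=2yxy-y^2x-xy^2=0$ says that
$$2\beta_n\beta_{n+2}=\beta_{n+1}(\beta_n+\beta_{n+2}).$$
If two adjacent indices are marked, then all are, and the numbers $1/\beta_n$ form an arithmetic progression. In this case $[x,y]$ acts as a multiple of $y^2$, and $y_k$ as a multiple of $y^{k+1}$. So $I$ acts as zero, and $\Sigma$ is abelian.

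Otherwise $y^2=yxy=0$, and $0=w_3=2yx^3y-3yx^2yx-3xyx^2y$. Applying this to $v_n$ with $n$ marked shows that all gaps between marked indices, except possibly the last, are at least four.

Suppose there are five marked indices, and let $n<n'$ be the second and third. Let $k$ be the odd number in $\{n'-n-1,\ n'-n\}$. We use the expansion
$$w_j=yy_j-y_jy,\qquad y_j=\sum_i(-1)^i\binom jix^{j-i}yx^i .$$
Every word in $w_{k+2}$ begins or ends with $y$, so $w_{k+2}v_{n-1}=0$. On the other hand, $w_{k+2}v_n=-y_{k+2}yv_n\ne0$. The coefficients of $w_k$ on $v_{n-1},v_n,v_{n+1}$ are $\beta_n\beta_{n'}$ times $(0,2,0)$ if $k=n'-n-1$, and times $(-k,-k,0)$ if $k=n'-n$. Their second difference is nonzero, so $(\ad x)^2w_k$ does not kill $v_{n-1}$. Thus $w_{k+2}$ and $(\ad x)^2w_k$ are linearly independent elements of $I_{k+4}$, which is impossible.

Hence there are at most four marked indices, and every word with five letters $y$ acts as zero. The elements of $\Sigma$ are combinations of words with at least two letters $y$. So $\Sigma$ is nilpotent of class at most three.
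\end{proof}

Let $\f$ be the free Lie algebra on generators $a,b$ of degree one.

\begin{theorem}\label{two}
A non-solvable Carnot algebra of width two is isomorphic to exactly one of the following thirteen algebras $\f/R'$.

{\rm A.} Three extensions of $\n_1=\f/R$. Here $R$ is the ideal generated by $r_1=(\ad a)^3b$ and $r_2=(\ad b)^3a$, and $R'=R_4'\oplus R_{\ge5}$ with
$$R_4'=R_4,\quad\langle r_1\rangle\quad\text{or}\quad\langle r_1+r_2\rangle .$$

{\rm B.} Ten extensions of $\n_2=\f/R$. Here $R$ is the ideal generated by $u=(\ad b)^2a$ and $(\ad a)^5b$, and $R'=R_3'\oplus R_4'\oplus R_5\oplus R_6'\oplus R_{\ge7}$. The component $R_6'$ is $R_6$ or $[\f_1,R_5]$, and $(R_3',R_4')$ is one of
$$(R_3,R_4),\quad(0,R_4),\quad(0,\langle[a,u]\rangle),\quad(0,\langle[b,u]\rangle),\quad(0,\langle[a+b,u]\rangle).$$
\end{theorem}

\begin{proof}
The algebra $\p$ has width three. By Theorem \ref{growth} and Proposition \ref{solv}, our algebra is therefore $\f/R'$ with $R'\subset R$, where $\f/R$ is $\n_1$ or $\n_2$. The ideal $R/R'$ vanishes in every degree in which $\f/R$ has dimension two.

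For $\n_1$ this gives $R_5'=R_5$, hence $R'\supset R_{\ge5}$. The component $R_4'$ is the plane $R_4=\langle r_1,r_2\rangle$ or any line in it.

For $\n_2$ it gives $R_5'=R_5$ and $R_7'=R_7$, hence $R'\supset R_{\ge7}$. The space $[\f_1,R_5]\subset R_6'$ has codimension one in $R_6$, because its elements have degree at least two in $b$. If $u\in R'$, then $R_4'=R_4$. Otherwise $R_4'$ is the plane $R_4=[\f_1,u]$ or any line in it. All these choices give ideals with quotients of width two.

An isomorphism of Carnot algebras induces a graded one. It preserves the largest finite-dimensional graded ideal $R/R'$, so it comes from a graded automorphism of $\f/R$. In the basis $a,b$ these automorphisms are the diagonal and antidiagonal matrices for $\n_1$, and the diagonal matrices for $\n_2$ (compare \cite[\S4]{Mil}). They have two and three orbits, respectively, on the lines in $R_4$. This leaves $3+5\cdot2=13$ algebras.
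\end{proof}

\begin{remark}
Of the thirteen algebras only $\n_1$, $\n_2$ and $\n_2^3$ satisfy \eqref{3/2}; the last one has $R_3'=0$, $R_4'=R_4$, $R_6'=R_6$. If an algebra satisfying \eqref{3/2} maps onto $\m_0$, the kernel has no two consecutive nonzero components and is therefore central. So we recover the infinite-dimensional complex list of \cite{Mil}. A real Carnot algebra has the same width as its complexification. Hence the non-solvable real Carnot algebras of width two are exactly the graded real forms of the thirteen complex ones.
\end{remark}

\begin{remark}
The bound on the width is used in Lemmas \ref{pairing} and \ref{jordan}. We do not know whether Theorem \ref{main} remains true under the weaker assumption of linear growth.
\end{remark}

\end{document}
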